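\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
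\newcommand{\NA}{\mathrm{NA}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lim}{Lim}
\title[Calabi functionals and the optimal destabilizer]{Lower bounds of the $L^q$ Calabi functionals\protect\\and continuity of the optimal destabilizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Donaldson's formula for the infimum of the Calabi functional in every K\"ahler class and for every $L^q$-norm, $1\leq q\leq\infty$. The supremum in the formula is attained by a bounded geodesic ray. For $q>1$ this ray is a uniform limit of test configurations, so in the polarized case it is a continuous non-Archimedean metric. More generally, we describe the closure of the set of distributions of the scalar curvature by linear inequalities indexed by test configurations. The main estimate bounds a potential linearly by its entropy, given an upper bound for the scalar curvature.
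\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Calabi \cite{Cal82} proposed to find canonical K\"ahler metrics by minimizing the $L^2$-norm of the scalar curvature in a fixed class. Guided by the moment map picture, Donaldson \cite{Don05} bounded this norm from below by normalized Futaki invariants of test configurations and conjectured that the bound is sharp. Hisamoto \cite{His26} recently proved the conjecture for polarized manifolds, and left open whether the best bound is attained. We answer this question, and we extend the equality to all K\"ahler classes and all exponents.

We begin with notation. Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n\geq1$. No rationality is assumed for the class $\alpha=[\omega_0]$. Put $V=\alpha^n$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Let $\cH$ be the space of smooth $\varphi$ with $\omega_\varphi=\omega_0+dd^c\varphi>0$, and write $\MA(\varphi)=V^{-1}\omega_\varphi^n$. The scalar curvature $S_\varphi=\tr_{\omega_\varphi}\Ric(\omega_\varphi)$ has average $\bar S$, and we set
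\[
 \Cal_q(\varphi):=\norm{S_\varphi-\bar S}_{L^q(\MA(\varphi))}.
\]
Throughout, $p,q\in[1,\infty]$ are conjugate exponents. For a probability measure $\mu$ on $\R$, let $\mu^*$ be its nondecreasing quantile function on $(0,1)$, and put
\[
 \norm{\mu}_p:=\min_{c\in\R}\norm{\mu^*-c}_{L^p(0,1)}.
\]
A K\"ahler test configuration $\cT$ has a non-Archimedean K-energy $M^{\NA}(\cT)$, an associated geodesic ray $\ell^\cT$, and a Duistermaat--Heckman measure $\mu_\cT$. These are recalled in Section~\ref{sec:prelim}. We write $\norm{\cT}_p=\norm{\mu_\cT}_p$, which for $p=2$ is the usual $L^2$-norm. The class is \emph{K-semistable} if $M^{\NA}\geq0$ on all test configurations, and \emph{K-unstable} otherwise.

\begin{thm}\label{thm:main}
For every compact K\"ahler manifold, every K\"ahler class and every $1\leq q\leq\infty$,
\begin{equation}\label{eq:main}
 \inf_{\varphi\in\cH}\Cal_q(\varphi)=\sup_{\cT}\frac{(-M^{\NA}(\cT))_+}{\norm{\cT}_p},
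\end{equation}
where $\cT$ runs over test configurations of nonzero norm. If $\alpha=c_1(L)$, the supremum may be taken over normal ample algebraic test configurations.
\end{thm}

In particular, a class is K-semistable if and only if it contains metrics whose scalar curvatures converge \emph{uniformly} to a constant.

The second result concerns attainment. A geodesic ray $\ell$ has a velocity measure $\mu_\ell$, a norm $\norm{\ell}_p=\norm{\mu_\ell}_p$, and a radial K-energy $M^{\rad}(\ell)$.

\begin{thm}\label{thm:attain}
Suppose that $\alpha$ is K-unstable, and let $m_q>0$ be the common value in \eqref{eq:main}.
\begin{enumerate}
\item There are a geodesic ray $\ell$ and a constant $C$ with
\[
 \norm{\ell}_p=1,\qquad M^{\rad}(\ell)=-m_q,\qquad \abs{\ell_t}\leq Ct.
\]
\item If $q>1$, the ray can be chosen so that $\MA(\ell_t)\leq e^{Ct}\MA(0)$ and so that, for some test configurations $\cT_j$,
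\[
 \sup_X\big|\ell^{\cT_j}_{t/j}-\ell_t\big|\leq t/j\quad(t\geq0),\qquad
 j^{-1}M^{\NA}(\cT_j)\longrightarrow M^{\rad}(\ell).
\]
If moreover $\alpha=c_1(L)$, then $\ell$ is the ray of a continuous plurisubharmonic non-Archimedean metric $\phi$ on $L$, and $M^{\NA}(\phi)=-m_q$.
\item If $q>1$, then $\Cal_q$ has a minimizing sequence with uniformly bounded scalar curvature.
\end{enumerate}
\end{thm}

For $q=2$ the optimal ray is unique by Xia \cite{Xia21}, so this is a regularity theorem for his ray. Thus the supremum in Donaldson's conjecture is a maximum over continuous metrics. It need not be a maximum over test configurations, as we deduce from an example of Sz\'ekelyhidi in Proposition~\ref{prop:example}.

Formula \eqref{eq:main} computes the distance from the origin to the image of a moment map. The same method computes the distance from any point. Let $\nu_\varphi$ be the law of $S_\varphi-\bar S$ under $\MA(\varphi)$, and put
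\[
 \pair{\mu,\nu}:=\int_0^1\mu^*\nu^*,\qquad W_q(\mu,\nu):=\norm{\mu^*-\nu^*}_{L^q(0,1)}.
\]

\begin{thm}\label{thm:law}
Let $1\leq q<\infty$, and let $\nu$ be a probability measure on $\R$ with finite $q$-th moment and mean zero. Then
\begin{equation}\label{eq:law}
 \inf_{\varphi\in\cH}W_q(\nu_\varphi,\nu)
 =\sup_{\cT}\frac{\big(-M^{\NA}(\cT)-\pair{\mu_\cT,\nu}\big)_+}{\norm{\cT}_p}.
\end{equation}
Hence $\nu$ is a limit of measures $\nu_\varphi$ if and only if $M^{\NA}(\cT)+\pair{\mu_\cT,\nu}\geq0$ for all $\cT$. In particular, the closure of $\{\nu_\varphi^*:\varphi\in\cH\}$ in $L^q(0,1)$ is convex.
\end{thm}

The last assertion is the analogue, for the scalar curvature, of Kirwan's convexity theorem \cite{Kir84}.

We now compare these statements with earlier work. Lower bounds for $\Cal_q$ go back to \cite{Don05,His16}, where $\mu_\cT$ is centered at its barycenter. Minimizing over $c$ gives a stronger bound, which is the same for $p=2$. Xia \cite{Xia21} proved the $L^2$ equality between metric slopes and finite-energy rays. Hisamoto \cite{His26} and Li--Wang \cite{LW26} showed that the infimum of the metric slope is the infimum over smooth metrics, by solving Streets' resolvent equation or a regularization of it. Hisamoto deduced \eqref{eq:main} for $q=2$ and $\alpha=c_1(L)$. Li--Wang deduced that $\inf\Cal_2=0$ for K-semistable real ample classes.

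K.~Zhang \cite{Zha26} constructs optimal rays in the finite-energy spaces $\cE^p$, $p\geq1$, and relates their slopes to an $L^q$ version of the Calabi energy. We therefore claim no novelty for the existence of a finite-energy optimal ray, or for its relation to $\Cal_q$ when $p<\infty$. The points here are its boundedness and continuity, the passage to test configurations in all classes and exponents, and Theorem~\ref{thm:law}. For the toric optimal destabilizer, see Li--Sheng--Yao \cite{LSY26}. Sha \cite{Sha26} characterizes the existence of metrics of positive scalar curvature by a stability condition. Tian--Zhang \cite{TZ26} exhibit a non-algebraic ray of slope zero in a semistable class.

On the algebraic side, Trusiani \cite{Tru26a,Tru26b} proved that non-Archimedean entropy can be approximated by test configurations, in both the polarized and the transcendental case. Such an approximation in $d_1$ does not control $L^p$-norms. In Section~\ref{sec:approx} we prove a version with uniform bounds, based on a variant of his discrepancy estimate.

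The proof runs as follows. Let $v$ be the terminal velocity of the geodesic from $0$ to $\varphi$. For Theorem~\ref{thm:main} we solve, up to a small error,
\[
 S_\varphi-\bar S=\kappa\abs{v}^{p-2}v,
\]
and let $\kappa\to0$. For $p=2$ this is the resolvent equation, and our degree argument follows the strategy of \cite{His26}. In the unstable case the length $T$ of the geodesic tends to infinity. One has $v\leq CT$ and entropy at most $CT$, so the scalar curvature is bounded above independently of $\kappa$. The key point, Proposition~\ref{prop:linear}, is that the $C^0$-estimate of Chen--Cheng can be made \emph{linear} in the entropy. It gives $v\geq-CT$, so the geodesics converge to a bounded ray.

\section{Preliminaries on K\"ahler potentials and test configurations}\label{sec:prelim}

\subsection{Energy functionals}
Let $E$ be the Monge--Amp\`ere energy, with $E(0)=0$ and $dE=\MA$. For a closed $(1,1)$-form $\theta$, put
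\[
 E_\theta(\varphi)=\frac1V\sum_{j=0}^{n-1}\int_X\varphi\,\theta\wedge\omega_\varphi^j\wedge\omega_0^{n-1-j},\qquad
 J_\theta=E_\theta-\bar\theta E,
\]
where $\bar\theta=n[\theta]\cdot\alpha^{n-1}/V$. With $F=\log(\omega_\varphi^n/\omega_0^n)$, the K-energy is
\[
 M=H+R,\qquad H(\varphi)=\int_XF\MA(\varphi),\qquad R=\bar SE-E_{\Ric(\omega_0)}.
\]
We write $\Delta_\varphi=\tr_\varphi dd^c$, where $\tr_\varphi=\tr_{\omega_\varphi}$. Fix $\Lambda>0$ such that $\chi:=\Ric(\omega_0)+\Lambda\omega_0>0$. Since $J_{\omega_0}$ is Aubin's functional $I-J$,
\begin{equation}\label{eq:twist}
 M+J_\chi=H+\Lambda J_{\omega_0}\geq0.
\end{equation}

A geodesic always means a plurisubharmonic (psh) geodesic in the finite-energy space $(\cE^1,d_1)$. Rays start at $0$, and $M^{\rad}(\ell)=\lim_{t\to\infty}M(\ell_t)/t$. We use the following known facts.

\begin{prop}\label{prop:facts}\leavevmode
\begin{enumerate}
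\item \textup{(\cite{Dar15,BDL17})} For $u,w\in\cE^1$ one has $E(w)-E(u)\leq\int_X(w-u)\MA(u)$ and $\abs{E(w)-E(u)}\leq d_1(u,w)\leq\sup\abs{u-w}$. The equality $d_1(u,w)=E(w)-E(u)$ holds if and only if $u\leq w$. Both $\sup u$ and $\abs{R(u)}$ are at most $C(1+d_1(0,u))$.
\item \textup{(\cite{BB17,BDL17,BBEGZ19})} The functional $M$ is lower semicontinuous on $\cE^1$ and convex along geodesics. The sets $\{d_1(0,\cdot)\leq C,\ M\leq C\}$ are compact. The $d_1$-distance between two geodesics is convex in time, and limits of geodesics are geodesics.
\item \textup{(\cite[Appendix A]{BBJ21}, \cite{Dar15})} There is $\vartheta\in(0,1)$ with the following property. If $u,u',w$ are $\omega_0$-psh and bounded in absolute value by $B\geq1$, then each of
\[
 \int_X(u-u')\MA(w),\qquad \int_Xw\,(\MA(u)-\MA(u')),\qquad R(u)-R(u')
\]
is at most $Cd_1(u,u')^\vartheta B^{1-\vartheta}$ in absolute value.
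\item \textup{(\cite[Section 3]{BDL20}, \cite[Proposition 2.3]{His26})} If $\gamma$ is the geodesic from $\varphi\in\cH$ to $u\in\cE^1$ and $s\geq0$, then
\[
 (M+sJ_\chi)(u)-(M+sJ_\chi)(\varphi)\geq-\int_X\big[S_\varphi-\bar S-s(\tr_\varphi\chi-\bar\chi)\big]\dot\gamma_0\MA(\varphi).
\]
\end{enumerate}
\end{prop}

\subsection{Velocity measures}
Let $\varphi$ be a K\"ahler potential of class $C^2$, and let $\gamma_t$, $0\leq t\leq1$, be the geodesic from $\varphi$ to $u\in\cE^1$. Denote by $\mu_{\varphi,u}$ the law of $\dot\gamma_0$ under $\MA(\varphi)$. If $\varphi$ is smooth, or if $u$ is also a $C^2$ K\"ahler potential, the distance formula of \cite{Dar15,BDL20,DNL22} gives
\begin{equation}\label{eq:d1}
 \int_\R\abs{\lambda-c}\,d\mu_{\varphi,u}(\lambda)=d_1(\varphi+c,u)\qquad(c\in\R).
\end{equation}
Recall that probability measures converge in $W_1$ as soon as the integrals of $\abs{\lambda-c}$ converge to the right limit for every $c$.

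For a geodesic $\ell$ starting at $0$, let $\mu_\ell$ be the law of $\dot\ell_0$ under $\MA(0)$. Then $d_1(ct,\ell_t)=t\int\abs{\lambda-c}\,d\mu_\ell$. Moreover,
\begin{equation}\label{eq:support}
 \supp\mu_\ell\subset[a,b]\quad\Longleftrightarrow\quad at\leq\ell_t\leq bt\ \text{ for all }t.
\end{equation}
Indeed, suppose the support condition holds. Convexity in $t$ gives $\ell_t\geq t\dot\ell_0\geq at$ almost everywhere, hence everywhere. Also $d_1(ct,\ell_t)-ct$ is constant for $c\geq b$ and equals $-E(\ell_t)$ for large $c$. So $\ell_t\leq bt$ by Proposition~\ref{prop:facts}(1). The converse is clear. A ray is called \emph{bounded} if \eqref{eq:support} holds for some $a,b\in\R$.

\begin{lem}\label{lem:velocity}
For a $C^2$ K\"ahler potential $\varphi$, let $v_\varphi$ be the left derivative at $t=1$ of the geodesic $\gamma$ from $0$ to $\varphi$. Then $v_{\varphi+c}=v_\varphi+c$ and $\varphi\leq v_\varphi\leq\sup\varphi$. The law of $v_\varphi$ under $\MA(\varphi)$ is $\mu_{0,\varphi}$. The map $\varphi\mapsto v_\varphi$ is continuous from $C^2$ to $L^r$ for every $r<\infty$.
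\end{lem}
\begin{proof}
The first assertion is clear, and the second follows from $\varphi-(1-t)\sup\varphi\leq\gamma_t\leq t\varphi$. Applying \eqref{eq:d1} at the two endpoints identifies the law. Taking $c$ very negative gives $\int v_\varphi\MA(\varphi)=E(\varphi)$.

If $\varphi_j\to\varphi$ in $C^2$, the geodesics converge uniformly. Since $v_\varphi=\sup_{h>0}(\varphi-\gamma_{1-h})/h$, we get $\liminf v_{\varphi_j}\geq v_\varphi$ pointwise. The functions $v_{\varphi_j}$ are uniformly bounded, and $\int v_{\varphi_j}\MA(\varphi)\to E(\varphi)=\int v_\varphi\MA(\varphi)$. Hence they converge in $L^1$, and so in $L^r$.
\end{proof}

The next lemma is the standard way of producing rays; compare \cite{BBJ21,Zha26}.

\begin{lem}\label{lem:compact}
Let $\ell^j$ be geodesics starting at $0$ and defined on intervals which exhaust $[0,\infty)$. Suppose that $\int\abs\lambda\,d\mu_{\ell^j}\leq C$ and $M(\ell^j_t)\leq a_jt$, with $a_j$ bounded. Along a subsequence, $\ell^j_t\to\ell_t$ in $d_1$ for every $t$, where $\ell$ is a geodesic ray, and
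\[
 W_1(\mu_{\ell^j},\mu_\ell)\to0,\qquad M^{\rad}(\ell)\leq\liminf a_j.
\]
A uniform bound $\MA(\ell^j_t)\leq e^{Ct}\MA(0)$ passes to the limit.
\end{lem}
\begin{proof}
The paths are uniformly $d_1$-Lipschitz, so Proposition~\ref{prop:facts}(2) and the Arzel\`a--Ascoli theorem give the ray and the bound on $M^{\rad}$. The velocity measures converge by \eqref{eq:d1}. Finally, convergence in $d_1$ implies weak convergence of Monge--Amp\`ere measures.
\end{proof}

\subsection{Test configurations and the lower bound}
A \emph{model} is a manifold $\cX$ obtained from $X\times\mP^1$ by successive blow-ups of smooth $\C^*$-invariant centers lying over $\tau=0$, such that the central fiber $\cX_0$ has simple normal crossing support. A \emph{vertical divisor} is an $\R$-divisor supported on $\cX_0$. Divisors and classes are identified with their pull-backs to higher models.

For a vertical divisor $D=\sum d_iE_i$, choose $S^1$-invariant Hermitian metrics on the bundles $\cO(E_i)$, with canonical sections $s_i$. Let $u_D^t$ be the restriction of $-\sum d_i\log\abs{s_i}^2$ to the fiber $\tau=e^{-t/2}$, $t\geq0$, viewed as a function on $X$. It is uniformly Lipschitz in $t$. Up to $O(1)$, it is independent of choices, it is linear and monotone in $D$, and $u^t_{\cX_0}=t$.

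A \emph{test configuration} is a pair $\cT=(\cX,D)$ such that $\cA=\alpha+[D]$ is relatively K\"ahler; see \cite{SD18,DR17}. In this case we choose the metrics so that $u_D^t\in\cH$. We put
\begin{align*}
 K_\cX^{\log}&:=K_{\cX/X\times\mP^1}+\cX_{0,\red}-\cX_0,\\
 M^{\NA}(\cT)&:=\frac{(K_\cX^{\log}+K_X)\cdot\cA^n}V+\frac{\bar S\,\cA^{n+1}}{(n+1)V}.
\end{align*}

\begin{prop}[\cite{BHJ19,SD18,DR17}]\label{prop:slopes}
Let $\cT=(\cX,D)$ be a test configuration and $D'$ a vertical divisor on $\cX$. The slopes at $t=\infty$ of
\[
 E(u_D^t),\qquad\int_Xu^t_{D'}\MA(u_D^t),\qquad H(u_D^t),\qquad M(u_D^t)
\]
are respectively $\cA^{n+1}/((n+1)V)$, $D'\cdot\cA^n/V$, $K_\cX^{\log}\cdot\cA^n/V$ and $M^{\NA}(\cT)$. There is a unique geodesic ray $\ell^\cT$ with $\ell^\cT_t=u_D^t+O(1)$. For every model $\cX$,
\begin{equation}\label{eq:volume}
 \int_X\exp\big(u^t_{K_\cX^{\log}}\big)\MA(0)=O(t^n)\qquad(t\to\infty).
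\end{equation}
\end{prop}

We set $\mu_\cT:=\mu_{\ell^\cT}$. Suppose that $\alpha=c_1(L)$. The ray $\ell$ of any normal ample algebraic test configuration satisfies $M^{\rad}(\ell)\leq M^{\NA}$ \cite[Proposition 5.1]{Xia21}, and $\mu_\ell$ is its algebraic Duistermaat--Heckman measure \cite{His16}. Thus the next proposition applies to such configurations as well.

\begin{prop}\label{prop:lower}
Let $\varphi\in\cH$, and let $\nu$ have mean zero and finite $q$-th moment. For every bounded ray $\ell$ and every test configuration $\cT$,
\begin{align*}
 -M^{\rad}(\ell)-\pair{\mu_\ell,\nu}&\leq\norm\ell_pW_q(\nu_\varphi,\nu),\\
 -M^{\NA}(\cT)-\pair{\mu_\cT,\nu}&\leq\norm\cT_pW_q(\nu_\varphi,\nu).
\end{align*}
\end{prop}
\begin{proof}
Let $(u_t,\mu)$ be $(\ell_t,\mu_\ell)$ or $(u_D^t,\mu_\cT)$. Proposition~\ref{prop:facts}(4) and the Hardy--Littlewood rearrangement inequality give $M(u_t)\geq M(\varphi)-\pair{\mu_{\varphi,u_t},\nu_\varphi}$. By \eqref{eq:d1}, the dilation of $\mu_{\varphi,u_t}$ by $1/t$ tends to $\mu$ in $W_1$. Hence the slope of $M(u_t)$ is at least $-\pair{\mu,\nu_\varphi}$. Since $\nu_\varphi$ and $\nu$ have mean zero, for every $c$ we have
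\[
 \pair{\mu,\nu_\varphi}-\pair{\mu,\nu}=\int_0^1(\mu^*-c)(\nu_\varphi^*-\nu^*).
\]
H\"older's inequality completes the proof.
\end{proof}

\section{A priori $C^0$-estimates linear in the entropy}\label{sec:C0}

In this section $L^r$-norms are taken with respect to $\MA(0)$. The first lemma is a logarithmic form of Ko\l odziej's estimate. Comparison with an auxiliary equation is used in the same spirit in \cite{GPT23}.

\begin{lem}\label{lem:comparison}
Let $u,\psi$ be bounded $\omega_0$-psh functions. Let $a,K\geq0$ and $\delta,k>0$, with $a+\delta<1$. Suppose that, for some function $f\geq0$,
\[
 \MA(u)\leq a^n\MA(\psi)+f\MA(0),\qquad\norm f_3\leq e^K,\qquad\int_Xe^{k(a\psi-u)}\MA(0)\leq e^K.
\]
Then $a\psi-u\leq k^{-1}(7K+6n\log\delta^{-1})+C_0$, where $C_0$ depends only on $(X,\omega_0)$.
\end{lem}
\begin{proof}
Put $s=k^{-1}(7K+6n\log\delta^{-1})$ and $\Omega=\{a\psi-u>s\}$. The volume of $\Omega$ is at most $e^{K-ks}$. By H\"older's inequality, $g=\delta^{-n}f\mathbf 1_\Omega$ satisfies
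\[
 \norm g_2\leq\delta^{-n}e^{K+(K-ks)/6}=1.
\]
By \cite{Kol98} there is an $\omega_0$-psh function $w$ with $\MA(w)=(g+1-\norm g_1)\MA(0)$ and $-C_0\leq w\leq0$.

The function $\rho=a\psi+\delta w-s$ is $\omega_0$-psh, and $\{u<\rho\}\subset\Omega$. On this set,
\[
 \MA(\rho)\geq\MA(u)+(1-a-\delta)^n\MA(0).
\]
The comparison principle $\int_{\{u<\rho\}}\MA(\rho)\leq\int_{\{u<\rho\}}\MA(u)$ shows that the set has zero volume. Hence $u\geq\rho$ everywhere.
\end{proof}

The auxiliary equation in the next proof is that of Chen--Cheng \cite{CC21}. A pluripotential treatment of their estimate is due to Deruelle and Di Nezza. That a one-sided hypothesis suffices was observed in \cite[Lemma 5.1]{His26} and \cite{LW26}. What we need in addition is the linear dependence on $H$.

\begin{prop}\label{prop:linear}
Let $\varphi\in\cH$ and $K\geq0$ satisfy $\Delta_\varphi F\geq-K(1+\tr_\varphi\omega_0)$. Then
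\[
 \sup\varphi-\inf\varphi+\sup F\leq C(1+H(\varphi)),
\]
where $C$ depends only on $K$ and $(X,\omega_0)$.
\end{prop}
\begin{proof}
Normalize $\sup\varphi=0$. Fix $\beta\in(0,1]$ such that $\int e^{-\beta u}\MA(0)\leq C$ for all $\omega_0$-psh $u$ with $\sup u=0$. Put $A=\int\sqrt{1+F^2}\MA(\varphi)$, so that $1\leq A\leq2+H(\varphi)$. By Yau's theorem there is $\psi\in\cH$ with
\[
 \MA(\psi)=A^{-1}\sqrt{1+F^2}\MA(\varphi),\qquad\sup\psi=0.
\]
Set $\e=\beta/4$, $\lambda=K+2$ and $a=\e/\lambda$.

Where $F\geq Aa^{-n}$ we have $\MA(\varphi)\leq a^n\MA(\psi)$. Therefore
\[
 \MA(\varphi)\leq a^n\MA(\psi)+e^{Aa^{-n}}\MA(0).
\]
Lemma~\ref{lem:comparison}, with $k=\beta$ and $\delta=1/2$, gives $\e\psi-\lambda\varphi\leq CA$.

Since $\lambda\geq K+\e$, the arithmetic--geometric mean inequality yields
\[
 \Delta_\varphi(F+\e\psi-\lambda\varphi)\geq-K-n\lambda+n\e\big(A^{-1}\sqrt{1+F^2}\big)^{1/n}.
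\]
So $F\leq CA$ at a maximum point of $F+\e\psi-\lambda\varphi$. Together with the previous bound, this gives $F+\e\psi-\lambda\varphi\leq CA$ on $X$. As $\varphi\leq0$,
\begin{equation}\label{eq:Fpsi}
 F\leq CA-\e\psi.
\end{equation}

It follows that $\norm{e^F}_4\leq e^{CA}$. The densities of $\MA(\varphi)$ and $\MA(\psi)$ are both at most $C(1+e^{4F/3})$, so their $L^3$-norms are at most $e^{CA}$. Lemma~\ref{lem:comparison} with $a=0$ now gives $\varphi,\psi\geq-CA$. Then \eqref{eq:Fpsi} gives $F\leq CA$.
\end{proof}

We also need to carry the bound for $F$ from the endpoint of a geodesic to its interior. The computation is the one behind the convexity of the K-energy. For an analogous estimate of the Laplacian, see \cite{DL20}.

\begin{lem}\label{lem:density}
Let $\gamma$ be the geodesic from $0$ to $\varphi\in\cH$, and put $b=\sup(F-\Lambda\varphi)$. Then $\MA(\gamma_t)\leq e^{\Lambda\gamma_t+bt}\MA(0)$ for $0\leq t\leq1$.
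\end{lem}
\begin{proof}
Let $U=U_\e$ be Chen's smooth $\e$-geodesic \cite{Chen00}, on the product of $X$ and the cylinder with coordinate $w=t+\sqrt{-1}y$. Locally, let $\Phi$ be the sum of $U$ and a potential of $\omega_0$. Let $G$ be the complex Hessian of $\Phi$, let $g$ be its spatial block, and let $g_0$ be the matrix of $\omega_0$. The equation is $\det G=\e\det g_0$. Put $\tilde F=\log(\det g/\det g_0)$ and $\Delta_G=G^{a\bar b}\partial_a\partial_{\bar b}$.

Apply $g^{i\bar j}\partial_i\partial_{\bar j}$ to the logarithm of the equation. This gives
\[
 \Delta_G\log\det g=-\tr_g\Ric(\omega_0)+Q_1-Q_2.
\]
Here $Q_1$ and $Q_2$ are squared norms of the tensor $\Phi_{ai\bar b}$. Both use $G^{-1}$ on the index $a$ and $g^{-1}$ on the spatial index $i$. On the index $\bar b$, $Q_1$ uses $G^{-1}$, while $Q_2$ uses $g^{-1}$ extended by zero. Since $G^{-1}\geq g^{-1}\oplus0$, we have $Q_1\geq Q_2$. Using $\Delta_GU=n+1-\tr_G\omega_0$, we obtain
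\[
 \Delta_G(\tilde F-\Lambda U)\geq(\tr_G-\tr_g)\chi+\Lambda\tr_g\omega_0-(n+1)\Lambda\geq-(n+1)\Lambda.
\]
Also $\Delta_G(t^2)=G^{w\bar w}/2=e^{\tilde F}/(2\e)$.

Fix $\eta>0$. The function $\tilde F-\Lambda U-bt+\eta(t^2-t)$ is nonpositive on the boundary. At an interior maximum, $e^{\tilde F}\leq2\e(n+1)\Lambda/\eta$. As $U_\e$ is uniformly bounded, the function is negative at such a point when $\e$ is small. So it is nonpositive everywhere. Now let $\e\to0$, so that $U_\e\to\gamma$ uniformly, and then let $\eta\to0$.
\end{proof}

\section{A prescribed scalar curvature equation and Leray--Schauder degree}\label{sec:equation}

In this section we fix $1<p<\infty$ and $0<\kappa\leq1$. We also fix a probability measure $\nu$ of mean zero whose quantile function $\sigma=\nu^*$ is continuous on $[0,1]$. For Theorems~\ref{thm:main} and \ref{thm:attain}, only $\sigma=0$ is needed.

\subsection{The equation}
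Let $\varphi$ be a $C^2$ K\"ahler potential and $v=v_\varphi$. Call $\varphi$ \emph{centered} if $\int\abs v^{p-2}v\MA(\varphi)=0$. This can be achieved by adding a unique constant. For centered $\varphi$, put
\[
 T:=\norm v_{L^p(\MA(\varphi))}=\norm{\mu_{0,\varphi}}_p\geq d_1(0,\varphi).
\]

Give $X\times[0,1]$ the measure $\MA(\varphi)\otimes dy$. The function $v(x)+y$ has a $1$-Lipschitz distribution function $\Phi$. Hence
\[
 Y(x,y):=\sigma\big(\Phi(v(x)+y)\big)
\]
has law $\nu$. Define
\[
 \Gamma_0:=\int_0^1Y(\cdot,y)\,dy,\qquad\Gamma(\varphi):=\Gamma_0+\kappa\abs v^{p-2}v,
\]
and extend $\Gamma$ to all potentials by $\Gamma(\varphi+c)=\Gamma(\varphi)$. Then $\int\Gamma(\varphi)\MA(\varphi)=0$. By Lemma~\ref{lem:velocity}, $\Gamma$ is continuous from $C^2$ to $L^r$ for every $r<\infty$. We will solve $S_\varphi-\bar S=\Gamma(\varphi)$ approximately.

Note that $\abs{\Gamma_0}\leq\norm\sigma_\infty$ and
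\begin{equation}\label{eq:pairing}
 \int_X\Gamma_0v\MA(\varphi)\geq\max\big\{0,\ \pair{\mu_{0,\varphi},\nu}-2\norm\sigma_\infty\big\}.
\end{equation}
The first lower bound holds because $\Gamma_0$ is a nondecreasing function of $v$ with mean zero. For the second, $Y$ is a nondecreasing function of $v+y$. So the integral of $(v+y)Y$ equals $\pair{\mu',\nu}$, where $\mu'$ is the law of $v+y$. It remains to note that $\abs y\leq1$ and $W_1(\mu',\mu_{0,\varphi})\leq1$.

\subsection{Uniform estimates}
\begin{lem}\label{lem:apriori}
Let $0<s\leq1$, and let a centered $\varphi\in\cH$ solve
\begin{equation}\label{eq:path}
 S_\varphi-\bar S=(1-s)(\tr_\varphi\chi-\bar\chi)+sf.
\end{equation}
Assume that $\inf\Gamma(\varphi)-1\leq f\leq\sup\Gamma(\varphi)+1$ and $\int\abs{f-\Gamma(\varphi)}\abs v\MA(\varphi)\leq1$. Then
\begin{gather}
 M(\varphi)+\int_X\Gamma_0v\MA(\varphi)+\kappa T^p\leq1,\label{eq:energy}\\
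 \kappa(1+T)^{p-1}\leq C,\qquad\sup\abs\varphi+\sup\abs v+\sup F\leq C(1+T).\label{eq:bounds}
\end{gather}
The constant $C$ depends only on $(X,\omega_0)$, on $\norm\sigma_\infty$, and on an upper bound for $p$. In particular it is independent of $\kappa$ and $s$.
\end{lem}
\begin{proof}
The geodesic from $\varphi$ to $0$ has initial velocity $-v$. Proposition~\ref{prop:facts}(4) therefore gives
\[
 (M+(1-s)J_\chi)(\varphi)+s\int_Xfv\MA(\varphi)\leq0.
\]
By \eqref{eq:twist}, $M+(1-s)J_\chi\geq sM$. Dividing by $s$ proves \eqref{eq:energy}.

Proposition~\ref{prop:facts}(4) at the potential $0$ gives $M(\varphi)\geq-C_1T$, with $C_1=\Cal_\infty(0)$. By \eqref{eq:pairing} and \eqref{eq:energy}, $\kappa T^p\leq1+C_1T$. Treating $T\leq1$ and $T\geq1$ separately, we get $\kappa(1+T)^{p-1}\leq2^{p-1}(1+C_1)$.

Next, $v\leq\sup\varphi\leq C(1+T)$, so
\[
 f\leq\norm\sigma_\infty+1+\kappa\big(C(1+T)\big)^{p-1}\leq C.
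\]
Since $\Delta_\varphi F=-S_\varphi+\tr_\varphi\Ric(\omega_0)$, Proposition~\ref{prop:linear} applies with a uniform $K$. By \eqref{eq:energy}, $H(\varphi)\leq1-R(\varphi)\leq C(1+T)$. So $\sup F$ and the oscillation of $\varphi$ are at most $C(1+T)$. Finally, $\inf\varphi\leq E(\varphi)\leq\sup\varphi$ and $\abs{E(\varphi)}\leq T$. This bounds $\varphi$, and Lemma~\ref{lem:velocity} then bounds $v$.
\end{proof}

\begin{prop}[Chen--Cheng \cite{CC21}; see also {\cite[Proposition 5.2]{His26}}]\label{prop:CC}
Let $\varphi\in\cH$ satisfy $\sup\varphi=0$ and $\Delta_\varphi F=-h+\tr_\varphi\theta$, where $\theta$ is a smooth closed real $(1,1)$-form. Bounds for $H(\varphi)$, $\sup\abs h$ and $\sup\abs\theta_{\omega_0}$ imply a positive lower bound for $\omega_\varphi$ and a bound for $\varphi$ in $W^{4,r}$, for each $r<\infty$.
\end{prop}

For fixed $\kappa$ and $p$, the estimates \eqref{eq:bounds} bound $T$, hence also $H(\varphi)$ and $\abs f$. Thus there are $c\in(0,1)$ and $B>0$ such that every solution as in Lemma~\ref{lem:apriori}, renormalized to have $\int\varphi\,\omega_0^n=0$, lies in
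\[
 \cD:=\Big\{\varphi\in C^{2,1/2}(X):\ \int_X\varphi\,\omega_0^n=0,\ \ \omega_\varphi>c\,\omega_0,\ \ \norm\varphi_{C^{2,1/2}}<B\Big\}.
\]

\subsection{Existence of approximate solutions}
\begin{prop}\label{prop:existence}
There is a centered $\varphi\in\cH$ which satisfies \eqref{eq:energy} and \eqref{eq:bounds}, and for which $f=S_\varphi-\bar S$ satisfies
\[
 \norm{f-\Gamma(\varphi)}_{L^q(\MA(\varphi))}\leq\kappa,\qquad\sup\abs f\leq\sup\abs{\Gamma(\varphi)}+\kappa.
\]
\end{prop}
\begin{proof}
For $\varphi\in\overline\cD$, we smooth $\Gamma(\varphi)$ by the heat semigroup of $\omega_0$ and put
\[
 f(\varphi):=e^{\eta\Delta_0}\Gamma(\varphi)-\int_Xe^{\eta\Delta_0}\Gamma(\varphi)\MA(\varphi).
\]
The set $\overline\cD$ is compact in $C^2$, so $\Gamma(\overline\cD)$ is compact in $L^q$. Hence $e^{\eta\Delta_0}\Gamma(\varphi)\to\Gamma(\varphi)$ in $L^q$ as $\eta\to0$, uniformly on $\overline\cD$. The heat semigroup also preserves upper and lower bounds. So we can fix $\eta>0$ such that, for all $\varphi\in\overline\cD$, the function $f(\varphi)$ satisfies both the two inequalities in the statement and the assumptions on $f$ in Lemma~\ref{lem:apriori}.

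Let $G(\varphi)$ be the solution of
\[
 \Delta_\varphi G=\tr_\varphi\chi-\bar\chi-f(\varphi),\qquad\int_XG\,\omega_0^n=0.
\]
It exists because the right-hand side has mean zero for $\MA(\varphi)$. By Schauder theory, $G\colon\overline\cD\to C^{2,1/2}$ is bounded and continuous. For $r,s\in[0,1]$, let $\psi=\Psi_{r,s}(\varphi)$ be the solution of
\[
 \omega_\psi^n=e^{r\Lambda\varphi+sG(\varphi)+b}\omega_0^n,\qquad\int_X\psi\,\omega_0^n=0,
\]
where the constant $b$ normalizes the mass. Yau's estimates, followed by the Evans--Krylov and Schauder estimates, bound $\psi$ in $C^{4,1/2}$. By uniqueness, $\psi$ depends continuously on $(r,s,\varphi)$. Thus $\Psi$ is a compact homotopy, and $\Psi_{0,0}\equiv0\in\cD$.

Move $(r,s)$ along straight segments from $(0,0)$ to $(1,0)$ and then to $(1,1)$. Fixed points are smooth by elliptic bootstrapping. On the first segment, a fixed point satisfies $\omega_\varphi^n=e^{r\Lambda\varphi+b}\omega_0^n$, so it is $0$. On the second, it satisfies $F=\Lambda\varphi+sG+b$. Applying $\Delta_\varphi$ and using $\bar\chi=\bar S+n\Lambda$, we obtain \eqref{eq:path} with $f=f(\varphi)$. By the choice of $\cD$, no fixed point lies on $\partial\cD$. The Leray--Schauder degree of $\mathrm{id}-\Psi_{1,1}$ on $\cD$ is therefore $1$. A fixed point of $\Psi_{1,1}$, once centered, has the required properties.
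\end{proof}

\section{Recovery of the infimum by a bounded ray}\label{sec:recovery}

The following lemma is needed only when $\nu\neq\delta_0$. It says that a rapidly oscillating term can be added to the scalar curvature.

\begin{lem}\label{lem:oscillation}
Let $\varphi\in\cH$ and $q<\infty$. Let $h\in L^q(X\times[0,1])$ satisfy $\int_0^1h(\cdot,y)\,dy=0$. Then the law of $S_\varphi-\bar S+h$ under $\MA(\varphi)\otimes dy$ is a $W_q$-limit of measures $\nu_{\varphi_k}$ with $\varphi_k\in\cH$.
\end{lem}
\begin{proof}
By density we may assume that $h=\sum_ia_i(x)b_i(y)$ is a finite sum. Here the $a_i$ are smooth, with disjoint supports contained in coordinate charts, and the $b_i$ are smooth and $1$-periodic with mean zero. Let $x_i$ be the real part of a holomorphic coordinate on the $i$-th chart, and put $\rho_i=\tr_\varphi(dx_i\wedge d^cx_i)>0$. Choose periodic functions $B_i$ with $B_i''''=b_i$, and set
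\[
 \varphi_k=\varphi-k^{-4}\sum_ia_i\rho_i^{-2}B_i(kx_i).
\]
Then $\varphi_k-\varphi$ is $O(1/k)$ in $C^3$ and $O(1)$ in $C^4$. The scalar curvature is affine in the fourth derivatives, so
\[
 S_{\varphi_k}=S_\varphi-\Delta_\varphi^2(\varphi_k-\varphi)+O(1/k)=S_\varphi+\sum_ia_ib_i(kx_i)+O(1/k).
\]
By equidistribution, $\nu_{\varphi_k}$ converges weakly to the required law. The supports are uniformly bounded, so the convergence holds in $W_q$.
\end{proof}

\begin{thm}\label{thm:ray}
Let $1\leq q\leq\infty$, and let $\nu$ be as in Section~\ref{sec:equation}. If $q=\infty$, assume that $\nu=\delta_0$. Suppose that $m:=\inf_\cH W_q(\nu_\varphi,\nu)$ is positive. Then there is a bounded ray $\ell$ with
\begin{equation}\label{eq:optimal}
 \norm\ell_p=1,\qquad-M^{\rad}(\ell)-\pair{\mu_\ell,\nu}=m.
\end{equation}
If $q>1$, it can be chosen so that $\MA(\ell_t)\leq e^{Ct}\MA(0)$.
\end{thm}
\begin{proof}
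By Proposition~\ref{prop:lower}, it suffices to find a bounded ray with $\norm\ell_p\leq1$ and $-M^{\rad}(\ell)-\pair{\mu_\ell,\nu}\geq m$.

\emph{Step 1: a limit ray.} Fix $1<p<\infty$. Let $\varphi_\kappa$ be given by Proposition~\ref{prop:existence}, and let $T_\kappa$ be the corresponding value of $T$. Suppose that $\kappa T_\kappa^{p-1}\to\delta>0$ along a sequence $\kappa\to0$. Then $T_\kappa\to\infty$.

Let $\ell^\kappa$ be the geodesic from $0$ to $\varphi_\kappa$, parametrized by $[0,T_\kappa]$. Its velocity measure $\mu_\kappa$ is the law of $v/T_\kappa$. Thus $\norm{\mu_\kappa}_p^p=\int\abs\lambda^pd\mu_\kappa=1$. By \eqref{eq:bounds} and Lemma~\ref{lem:density},
\[
 \supp\mu_\kappa\subset[-C,C],\qquad\MA(\ell_t^\kappa)\leq e^{Ct}\MA(0).
\]
Convexity of $M$, together with \eqref{eq:pairing} and \eqref{eq:energy}, gives
\[
 \frac{M(\ell_t^\kappa)}t\leq\frac{M(\varphi_\kappa)}{T_\kappa}\leq-\kappa T_\kappa^{p-1}-\pair{\mu_\kappa,\nu}+\frac{1+2\norm\sigma_\infty}{T_\kappa}.
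\]
Lemma~\ref{lem:compact} now produces a ray $\ell$ such that
\begin{equation}\label{eq:limit}
 \begin{gathered}
 \norm\ell_p^p=\int\abs\lambda^pd\mu_\ell=1,\qquad-M^{\rad}(\ell)-\pair{\mu_\ell,\nu}\geq\delta,\\
 \abs{\ell_t}\leq Ct,\qquad\MA(\ell_t)\leq e^{Ct}\MA(0).
 \end{gathered}
\end{equation}
The constant $C$ depends on $p$ only through an upper bound.

\emph{Step 2: the case $1<q<\infty$.} Apply Lemma~\ref{lem:oscillation} to $\varphi_\kappa$ and $h=Y-\Gamma_0$. We have
\[
 \norm{S_{\varphi_\kappa}-\bar S+h-Y}_{L^q}\leq\kappa\norm{\abs v^{p-1}}_{L^q}+\kappa=\kappa T_\kappa^{p-1}+\kappa,
\]
and $Y$ has law $\nu$. Hence $m\leq\kappa T_\kappa^{p-1}+\kappa$. By \eqref{eq:bounds}, we can choose a sequence along which $\kappa T_\kappa^{p-1}\to\delta\geq m$, and Step 1 applies. Proposition~\ref{prop:lower} then shows that $\delta=m$.

\emph{Step 3: the case $q=\infty$.} Now $\sigma=0$. Use Proposition~\ref{prop:existence} with an auxiliary exponent $r\in(1,2]$ in place of $p$. By \eqref{eq:bounds},
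\[
 m\leq\Cal_\infty(\varphi_\kappa)\leq\kappa\big(C(1+T_\kappa)\big)^{r-1}+\kappa,
\]
with $C$ independent of $r$ and $\kappa$. Hence $T_\kappa\to\infty$ and $\liminf\kappa T_\kappa^{r-1}\geq C^{1-r}m$. Step 1 gives rays $\ell^r$ with $\norm{\ell^r}_r=1$ and $M^{\rad}(\ell^r)\leq-C^{1-r}m$. The last two bounds in \eqref{eq:limit} hold uniformly in $r$. Let $r\to1$ and apply Lemma~\ref{lem:compact}. The limit ray satisfies the same two bounds, and it has $\norm\ell_1=1$ and $M^{\rad}(\ell)\leq-m$.

\emph{Step 4: the case $q=1$.} The distance $W_q$ is nondecreasing in $q$. So for every $r\in(1,\infty)$, Step 2 gives a ray $\ell^r$ with
\[
 \int\abs\lambda^rd\mu_{\ell^r}=1,\qquad M^{\rad}(\ell^r)\leq-m-\pair{\mu_{\ell^r},\nu}.
\]
Let $r\to\infty$ and apply Lemma~\ref{lem:compact}. The limit ray satisfies the second inequality, and all absolute moments of $\mu_\ell$ are at most $1$. Thus $\supp\mu_\ell\subset[-1,1]$. So $\ell$ is bounded by \eqref{eq:support}, and $\norm\ell_\infty\leq1$.
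\end{proof}

\section{Approximation by test configurations with uniform bounds}\label{sec:approx}

Rays are approximated by multiplier ideals in \cite{BBJ21}. We take the multiplier ideals on a suitably high model, in order to control the entropy as well. Put $N=n+1$. For a quasi-psh function $W$, let $\cJ(W)$ be the sheaf of holomorphic functions $f$ for which $\abs f^2e^{-W}$ is locally integrable.

\subsection{Two lemmas on multiplier ideals}
The first lemma is Demailly's regularization \cite[Section 3]{Dem92}. We recall the proof, since we need the constant to be independent of $\theta$.

\begin{lem}\label{lem:demailly}
Let $(\cX,\Theta)$ be a compact K\"ahler manifold of dimension $N$. There is $c_0\geq1$ with the following property. For every smooth closed real $(1,1)$-form $\theta$ and every $\theta$-psh function $W$, there is a $(\theta+c_0\Theta)$-psh function $w$ such that
\[
 W\leq w+O(1),\qquad w=\log\sum\abs{f_i}^2+O(1)\ \text{ locally},
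\]
where the $f_i$ generate $\cJ(W)$. In particular $e^{w-W}$ is integrable. If $\cJ(W)$ becomes $\cO(-Z)$ on a log resolution, then $[\theta]+c_0[\Theta]-[Z]$ is nef.
\end{lem}
\begin{proof}
Fix finitely many coordinate balls $B_i''\Subset B_i'\Subset B_i$ such that the $B_i''$ cover $\cX$. Write $\theta=dd^ch_i$ on $B_i$. Put $w_i=\log\sum_k\abs{f_{ik}}^2-h_i$, where $(f_{ik})_k$ is an orthonormal basis of the holomorphic functions on $B_i$ for the weight $e^{-W-h_i}$. This function has the stated singularities. By the Ohsawa--Takegoshi theorem, $W\leq w_i+O(1)$.

On $B_i'\cap B_j'$ we have $w_i\leq w_j+C$, with $C$ depending only on the cover. To see this at a point $x$, take the extremal function for $w_i(x)$ and restrict it to a ball of fixed radius about $x$ inside $B_i\cap B_j$. Multiply it by $e^g$, where $g$ is holomorphic and $2\operatorname{Re}g=h_j-h_i$. Then cut it off, and correct it on $B_j$ by H\"ormander's estimate with the weight $W+h_j+N\log\abs{z-x}^2$. The value at $x$ is preserved, and the norm increases by a bounded factor.

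Choose smooth functions $\zeta_i\leq0$ which vanish on $B_i''$ and are less than $-C-1$ near $\partial B_i'$. Put $w(x)=\max\{w_i(x)+\zeta_i(x):x\in B_i'\}$. It suffices to take $c_0$ with $dd^c\zeta_i\geq-c_0\Theta$ for all $i$. The class in the last assertion contains a positive current with locally bounded potentials, so it is nef.
\end{proof}

The second lemma is a variant of Trusiani's discrepancy estimate on normalized blow-ups \cite[Proposition 3.1]{Tru26a}, \cite{Tru26b}.

\begin{lem}\label{lem:jacobian}
Let $\fa$ be an invariant ideal on a model $\cX$, cosupported in $\cX_0$. Let $\pi\colon\cY\to\cX$ be a higher model on which $\fa$ and $\cJ(\fa^N)$ become $\cO(-Z)$ and $\cO(-Z')$. Then $0\leq NZ-Z'\leq K_{\cY/\cX}$. For every nef class of the form $\cA=\pi^*\beta-c[Z]$,
\[
 (NZ-Z')\cdot\cA^n\geq(K_{\cY/\cX}-\cX_0)\cdot\cA^n.
\]
\end{lem}
\begin{proof}
The first assertion follows from $\fa^N\subset\cJ(\fa^N)=\pi_*\cO(K_{\cY/\cX}-NZ)$. For the second, let $E$ be a component of $\cY_0$ with $E\cdot\cA^n>0$. Let $a,b,e$ be the coefficients of $E$ in $Z$, $\cX_0$ and $K_{\cY/\cX}$. It suffices to show that
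\begin{equation}\label{eq:order}
 \ord_EZ'\leq Na+b-e.
\end{equation}
The class $\cA$ is pulled back from the blow-up of $\fa$, so the image of $E$ in this blow-up has dimension $n$. If $a=0$, it follows that $e=0$, and \eqref{eq:order} is clear.

Suppose $a>0$, and take a general point $y\in E$. Near $\pi(y)$, choose coordinates $z_j$ and generators $f_j$ of $\fa$, with $f_1$ generating the pull-back of $\fa$ at $y$. Among the functions $z_j$ and $f_j/f_1$ there are $n$, say $y_1,\dots,y_n$, whose restrictions to $E$ have independent differentials at $y$. Let $k-1$ of them be of the second kind. Put $h_i=z_j$ if $y_i=z_j$, and $h_i=f_j$ if $y_i=f_j/f_1$. Then
\[
 \Omega:=df_1\wedge dh_1\wedge\dots\wedge dh_n=f_1^{k-1}\,df_1\wedge dy_1\wedge\dots\wedge dy_n
\]
vanishes to order exactly $ka-1$ along $E$ near $y$.

Along any component $E'$ of $\cY_0$, the form $\Omega$ vanishes to order at least $k\ord_{E'}Z-1$. Indeed, it contains $k$ factors $df_j$, and the normal logarithmic differential can occur only once in a wedge product. Write $\Omega=J\,dz_1\wedge\dots\wedge dz_N$ and $g=\tau f_1^{N-k}J$. Then
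\[
 \ord_{E'}g+\ord_{E'}K_{\cY/\cX}\geq N\ord_{E'}Z
\]
for all $E'$, so $g\in\cJ(\fa^N)$. Since $\ord_Eg=Na+b-e-1$, we obtain \eqref{eq:order}.
\end{proof}

\subsection{Approximation of bounded rays}
\begin{prop}\label{prop:approx}
Let $\ell$ be a bounded ray with $M^{\rad}(\ell)<\infty$ and $\supp\mu_\ell\subset[\lambda_-,\lambda_+]$. There is a test configuration $\cT$ such that, for all $t\geq0$,
\begin{gather*}
 M^{\NA}(\cT)\leq M^{\rad}(\ell)+6N^2+3,\\
 d_1(\ell^\cT_t,\ell_t)\leq t,\qquad\supp\mu_\cT\subset[\lambda_--1,\lambda_++1].
\end{gather*}
If $\MA(\ell_t)\leq e^{Ct}\MA(0)$, one can also arrange that $\abs{\ell_t^\cT-\ell_t}\leq t$.
\end{prop}

The errors here are absolute constants. They will disappear when we rescale time.

\begin{proof}
Adding a multiple of $t$ to $\ell_t$, we may assume that $[\lambda_-,\lambda_+]=[0,B]$. Then $0\leq\ell_t\leq Bt$, and by convexity $\ell_t$ is $B$-Lipschitz in $t$. Below, $O(1)$ denotes a term which is bounded on $X\times[0,\infty)$ but may depend on the integer $k$ of Step 2. The constants $C$ do not depend on $k$.

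\emph{Step 1: choice of a model.} Let $\Lim$ denote the limit along a fixed free ultrafilter on the integers $t\geq1$. For a family of functions $h_t$ of at most linear growth, put
\[
 I(h):=\Lim\frac1t\int_Xh_t\MA(\ell_t),\qquad I(D):=I(u_D).
\]
This functional is linear and monotone, and $I(\cX_0)=1$. The number $H_\infty=\Lim H(\ell_t)/t$ is finite. Jensen's inequality reads
\begin{equation}\label{eq:jensen}
 \int_Xh\MA(\ell_t)\leq H(\ell_t)+\log\int_Xe^h\MA(0).
\end{equation}
As in \cite{Li22}, this and \eqref{eq:volume} give $I(K_\cY^{\log})\leq H_\infty$ for every model $\cY$.

Fix a model $\cX$ for which $I(K_\cX^{\log})\geq\sup_\cY I(K_\cY^{\log})-1$. For any model $\cY$ over $\cX$,
\begin{equation}\label{eq:logK}
 K_{\cY/\cX}-\cX_0\leq K_\cY^{\log}-K_\cX^{\log}\leq K_{\cY/\cX}.
\end{equation}
Hence
\begin{equation}\label{eq:small}
 I(K_{\cY/\cX})\leq2.
\end{equation}
Choose a vertical divisor $P$ on $\cX$ such that $\alpha+[P]$ contains a K\"ahler form $\Theta$. Let $c_0$ be the constant of Lemma~\ref{lem:demailly}.

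\emph{Step 2: multiplier ideals.} With $t=-\log\abs\tau^2$, put
\[
 W(x,\tau)=\ell_{\max\{t,0\}}(x)-B\log(1+\abs\tau^{-2}).
\]
This extends to an $S^1$-invariant $\theta$-psh function on $\cX$, where $\theta=\omega_0+B\omega_{\mathrm{FS}}$ lies in $\alpha+B[\cX_0]$. For an integer $k\geq2$, the ideal $\fa_k=\cJ(kW)$ is $S^1$-invariant, hence $\C^*$-invariant, and it is cosupported in $\cX_0$. By equivariant resolution it becomes $\cO(-Z_k)$ on a higher model. Put $D_k=kB\cX_0-Z_k$.

Let $w_k$ be given by Lemma~\ref{lem:demailly} for $kW$. Then $w_k-kW=u^t_{D_k}-k\ell_t+O(1)$ for $t\geq0$, and therefore
\begin{equation}\label{eq:multiplier}
 k\ell_t\leq u_{D_k}^t+O(1),\qquad\int_Xe^{u_{D_k}^t-k\ell_t}\MA(0)\leq e^{t+O(1)}.
\end{equation}
For the second inequality, the integrability of $e^{w_k-kW}$ shows that the left-hand side is integrable against $e^{-t}dt$, and the exponent is Lipschitz in $t$. The first inequality shows that $0\leq D_k\leq kB\cX_0$.

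We claim that
\begin{equation}\label{eq:three}
 I(D_k)\leq kI(\ell)+3.
\end{equation}
For another integer $l$, \eqref{eq:jensen} and \eqref{eq:multiplier} give $I(D_l)\leq lI(\ell)+H_\infty+1$. Since $lW\leq w_l+O(1)$, the function $\exp(w_k-\frac klw_l)$ is integrable on $\cX$. On a model $\cY$ resolving both ideals, this implies
\[
 D_k-\tfrac klD_l=\tfrac klZ_l-Z_k\leq K_{\cY/\cX}+\cX_0.
\]
By \eqref{eq:small}, $I(D_k)\leq kI(\ell)+\frac kl(H_\infty+1)+3$. Letting $l\to\infty$ proves \eqref{eq:three}.

\emph{Step 3: the discrepancy.} Let $\cY$, $Z=Z_k$ and $Z'$ be as in Lemma~\ref{lem:jacobian} for $\fa=\fa_k$. Put $r=k+2c_0$ and
\[
 D=\frac{D_k+2c_0P}r,\qquad D'=D+\frac{NZ-Z'}{Nr}.
\]
Apply Lemma~\ref{lem:demailly} to $kW$ and to $Nw_k$. It shows that each of $\alpha+[D]$ and $\alpha+[D']$ is the sum of a nef class and a positive multiple of $[\Theta]$. So there are arbitrarily small effective vertical divisors $G$ on $\cY$ such that
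\[
 \cA=\alpha+[D+G],\qquad\cA'=\alpha+[D'+G]
\]
are K\"ahler. Recall that $\cX_0\cdot\cA^n=V$. By Lemma~\ref{lem:jacobian} and continuity, we can choose $G\leq r^{-2}\cX_0$ so that
\begin{equation}\label{eq:disc}
 K_{\cY/\cX}\cdot\cA^n\leq(NZ-Z')\cdot\cA^n+2V.
\end{equation}

Put $u=u_{D+G}$, $u'=u_{D'+G}$ and $\ell'=(k\ell+2c_0u_P)/r$. These families are $\omega_0$-psh and are bounded in absolute value by $Ct+O(1)$. By \eqref{eq:multiplier}, $\ell'\leq u+O(1)\leq u'+O(1)$. Hence
\[
 x:=\Lim\frac{d_1(u'_t,\ell'_t)}t=\Lim\frac{E(u_t')-E(\ell_t')}t\leq C.
\]
By \eqref{eq:small}, \eqref{eq:three} and $NZ-Z'\leq K_{\cY/\cX}$,
\[
 I(u'-\ell')\leq\frac{3+2/N}r+\frac1{r^2}\leq\frac5r.
\]
Expanding the wedge product gives $\MA(\ell')\leq\MA(\ell)+\frac Cr\MA\big(\frac{\ell+u_P}2\big)$. Since $u'-\ell'$ is bounded below, parts (1) and (3) of Proposition~\ref{prop:facts} yield
\[
 x\leq\Lim\frac1t\int_X(u'_t-\ell'_t)\MA(\ell'_t)\leq\frac5r+\frac Crx^\vartheta.
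\]
This first shows that $x\leq C/r$, and then that $x\leq6/r$ for large $k$.

The difference $\cA'-\cA$ is effective and both classes are K\"ahler. So Proposition~\ref{prop:slopes} gives
\[
 \frac{(NZ-Z')\cdot\cA^n}{Nr}\leq(\cA')^N-\cA^N=NV\lim_{t\to\infty}\frac{E(u_t')-E(u_t)}t\leq NVx.
\]
With \eqref{eq:disc}, we conclude that for large $k$,
\begin{equation}\label{eq:discbound}
 K_{\cY/\cX}\cdot\cA^n\leq(6N^2+2)V.
\end{equation}

\emph{Step 4: conclusion.} Let $\cT=(\cY,D+G)$. We have $\abs{\ell'_t-\ell_t}\leq Ct/k+O(1)$, and $\Lim d_1(u_t,\ell_t')/t\leq x$. Hence $\Lim d_1(u_t,\ell_t)/t\leq C/k$. Convexity of the distance then gives $d_1(\ell^\cT_t,\ell_t)\leq Ct/k$.

The divisor $K_\cX^{\log}$ is a multiple of the difference of two divisors which define test configurations on $\cX$. So Propositions~\ref{prop:facts}(3) and \ref{prop:slopes} show that, as $k\to\infty$,
\[
 \frac{K_\cX^{\log}\cdot\cA^n}V\longrightarrow I(K_\cX^{\log})\leq H_\infty,\qquad
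 \lim_{t\to\infty}\frac{R(u_t)}t\longrightarrow\Lim\frac{R(\ell_t)}t.
\]
Now $M^{\NA}(\cT)=V^{-1}K_\cY^{\log}\cdot\cA^n+\lim R(u_t)/t$. By \eqref{eq:logK} and \eqref{eq:discbound}, it is at most $M^{\rad}(\ell)+6N^2+3$ for large $k$.

By the maximum principle on $[0,t_0]$ with $t_0\to\infty$, an inequality between two geodesic rays which holds up to $O(1)$ holds exactly. Since $-\frac Ck\cX_0\leq D+G\leq(B+\frac Ck)\cX_0$, the assertion on the support follows from \eqref{eq:support}. In the same way, $\ell'\leq u+O(1)$ gives $\ell_t^\cT\geq\ell_t-Ct/k$.

Finally, assume that $\MA(\ell_t)\leq e^{Ct}\MA(0)$, and put $a=1-1/k$. Then $kau_t\leq u_{D_k}^t+Ct+O(1)$. So \eqref{eq:multiplier} gives
\[
 \int_Xe^{k(au_t-\ell_t)}\MA(0)\leq e^{Ct+O(1)}.
\]
Apply Lemma~\ref{lem:comparison} to $\ell_t$ and $\psi=u_t$, with $\delta=1/(2k)$ and $K=Ct+O(1)$. It gives $u_t\leq\ell_t+Ct/k+O(1)$, hence $\ell_t^\cT\leq\ell_t+Ct/k$. Taking $k$ large completes the proof.
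\end{proof}

\section{Completion of the proof and the problem of attainment}\label{sec:conclusion}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:law}]
Formula \eqref{eq:main} is \eqref{eq:law} for $\nu=\delta_0$. For $q<\infty$, both sides of \eqref{eq:law} are $1$-Lipschitz in $\nu$ for $W_q$. We may therefore assume that $\nu^*$ is continuous on $[0,1]$. Let $m$ be the left-hand side. Proposition~\ref{prop:lower} shows that the right-hand side is at most $m$, so we may assume that $m>0$.

Take $\ell$ from Theorem~\ref{thm:ray}, and let $[\lambda_-,\lambda_+]$ be the convex hull of $\supp\mu_\ell$. Apply Proposition~\ref{prop:approx} to the ray $t\mapsto\ell_{jt}$, and call the result $\cT_j$. Then
\[
 j^{-1}M^{\NA}(\cT_j)\leq M^{\rad}(\ell)+\frac{6N^2+3}j,\qquad d_1(\ell^{\cT_j}_{t/j},\ell_t)\leq\frac tj.
\]
By \eqref{eq:d1}, the dilation of $\mu_{\cT_j}$ by $1/j$ converges to $\mu_\ell$ in $W_1$. It is supported in $[\lambda_--1/j,\lambda_++1/j]$. Therefore $j^{-1}\pair{\mu_{\cT_j},\nu}\to\pair{\mu_\ell,\nu}$, and $j^{-1}\norm{\cT_j}_p\to\norm\ell_p=1$, also when $p=\infty$. By \eqref{eq:optimal},
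\[
 \liminf_{j\to\infty}\frac{-M^{\NA}(\cT_j)-\pair{\mu_{\cT_j},\nu}}{\norm{\cT_j}_p}\geq m.
\]
This proves both formulas. Together with Proposition~\ref{prop:lower}, it also shows that $j^{-1}M^{\NA}(\cT_j)\to M^{\rad}(\ell)$. The remaining assertions of Theorem~\ref{thm:law} follow because $\pair{\mu_\cT,\nu}$ is linear in $\nu^*$.

Suppose that $\alpha=c_1(L)$. On a fixed model, a change of $D$ bounded by $\eta\cX_0$ changes $\ell_t^\cT$ by at most $\eta t$. So $M^{\NA}(\cT)$ and $\norm\cT_p$ are continuous in $D$. We may thus take $D$ rational, in which case $\cT$ is an ample algebraic test configuration. The opposite inequality for all normal ample test configurations was noted before Proposition~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attain}]
Assertion (1) and the density bound in (2) are Theorem~\ref{thm:ray} with $\nu=\delta_0$. The density bound allows us to use the last part of Proposition~\ref{prop:approx} in the preceding proof. This gives $\big|\ell^{\cT_j}_{t/j}-\ell_t\big|\leq t/j$.

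Let $\alpha=c_1(L)$. A ray of finite radial K-energy is the maximal ray of a finite-energy non-Archimedean metric $\phi$ \cite[Theorem 1.2]{Li22}, and $M^{\NA}(\phi)=M^{\rad}(\ell)$ \cite[Theorem 8.7]{BJ25}. After perturbing the $\cT_j$ to be algebraic, the uniform estimate shows that $\phi$ is a uniform limit of rescaled model metrics. Hence $\phi$ is continuous.

Assertion (3) is trivial for $q=\infty$. For $1<q<\infty$, take the potentials $\varphi_\kappa$ in Step 2 of the proof of Theorem~\ref{thm:ray}. They satisfy $\Cal_q(\varphi_\kappa)\leq\kappa T_\kappa^{p-1}+\kappa\to m_q$. By \eqref{eq:bounds}, $\abs{S_{\varphi_\kappa}-\bar S}\leq\kappa(C(1+T_\kappa))^{p-1}+\kappa$ is uniformly bounded.
\end{proof}

\subsection{The limiting scalar curvature and test configurations}
For the classical Calabi functional, the optimal ray determines the scalar curvature of every minimizing sequence.

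\begin{cor}\label{cor:limit}
Suppose that $\alpha$ is K-unstable. There is a unique probability measure $\nu_\infty$ such that
\[
 W_2(\nu_\varphi,\nu_\infty)^2\leq\Cal_2(\varphi)^2-m_2^2\qquad(\varphi\in\cH).
\]
It has compact support. If a test configuration $\cT$ attains the supremum in \eqref{eq:main} for $q=2$, then $\nu_\infty$ is an affine image of $\mu_\cT$.
\end{cor}
\begin{proof}
Let $\mu$ be the velocity measure of the ray in Theorem~\ref{thm:attain}, or that of a maximizing test configuration. Translate and dilate it to obtain a measure $\nu_\infty$ with mean zero and standard deviation $m_2$. Proposition~\ref{prop:lower} with $\nu=\nu_\varphi$ gives $\pair{\nu_\infty,\nu_\varphi}\geq m_2^2$. Hence
\[
 W_2(\nu_\varphi,\nu_\infty)^2=\Cal_2(\varphi)^2+m_2^2-2\pair{\nu_\infty,\nu_\varphi}\leq\Cal_2(\varphi)^2-m_2^2.
\]
Taking a minimizing sequence proves uniqueness.
\end{proof}

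The next statement shows that continuous metrics cannot be replaced by test configurations in Theorem~\ref{thm:attain}. The substance of it is Sz\'ekelyhidi's computation.

\begin{prop}\label{prop:example}
There is a K-unstable polarized surface on which no normal ample test configuration attains the supremum in \eqref{eq:main} for $q=2$.
\end{prop}
\begin{proof}
Sz\'ekelyhidi \cite{Sze09} studies circle-invariant metrics on a ruled surface over a curve of genus two. The momentum $x$ ranges over an interval $[1,b]$ determined by the polarization, and the volume pushes forward to a multiple of $x\,dx$. For large $b$ he constructs a minimizing sequence for $\Cal_2$ whose momentum profiles vanish, in the limit, on a subinterval of positive length. The scalar curvatures converge in $L^2$ to a function of $x$. This function is a nonzero multiple of $1/x$ on that subinterval, and it is affine on the two remaining intervals.

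By Corollary~\ref{cor:limit}, a translate of $\nu_\infty$ is the law of this function. On some interval, its density is the sum of a piecewise polynomial function and a nonzero multiple of $\abs s^{-3}$. But the absolutely continuous part of the Duistermaat--Heckman measure of an ample test configuration has piecewise polynomial density \cite[Theorem A]{BHJ17}. So $\nu_\infty$ is not an affine image of such a measure.
\end{proof}

\begin{rem}
Two finer questions are not settled here. For $q=1$ we obtain a bounded optimal ray, but not its continuity. For $q>1$ we do not know whether the Monge--Amp\`ere measure of the optimal non-Archimedean metric is supported on the dual complex of a single model.
\end{rem}

\end{document}
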